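# The rank of Drinfeld modular Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J_0(\mathfrak n)$ be the Jacobian of the Drinfeld modular curve of squarefree level $\mathfrak n\in\mathbb F_q[T]$. The analogue of a conjecture of Brumer and Murty predicts that its Mordell–Weil rank over $\mathbb F_q(T)$ is asymptotic to half its dimension. We prove this when $q$ tends to infinity and $\deg\mathfrak n\ge 14$ is fixed. We also prove the Birch and Swinnerton-Dyer conjecture for a quotient of $J_0(\mathfrak n)$ of asymptotically full dimension.

The main step is the Katz–Sarnak equidistribution law for newforms of squarefree level on $\mathrm{PGL}_2$ over an arbitrary curve. In place of a monodromy group we use an algebra obtained by applying Hecke functors to the intersection complex of a point.

## 0. Introduction

### 0.1. *The conjecture of Brumer and Murty*

For a large prime $p$, about half of the newforms of weight two and level $p$ have root number $-1$. Brumer [Bru] and Murty [Mur] conjectured that almost all of these forms vanish at the central point to the least order that their sign allows. In terms of the modular Jacobian this reads:

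**CONJECTURE.** *As $p\to\infty$, one has $\operatorname{rank}J_0(p)(\mathbb Q)\sim\frac12\dim J_0(p)$.*

Kowalski and Michel [Ko-Mi] obtained the lower bound with $7/16$ in place of $1/2$. With VanderKam [K-M-V] they bounded the analytic rank above with the constant $1.1891$. Bui, Pratt and Zaharescu [B-P-Z] obtained the conjecture for a sparse set of primes, assuming that Landau–Siegel zeros exist. A finer prediction, due to Katz and Sarnak, is that the zeros in this family are distributed like eigenvalues of random orthogonal matrices; see [I-L-S].

Over $\mathbb F_q(T)$ the modular curve is replaced by Drinfeld's curve $X_0(\mathfrak n)$. We prove the conjecture for its Jacobian in the limit of a large constant field.

**THEOREM 0.1.1.** *Fix $n\ge14$. Let $q$ tend to infinity through prime powers. Uniformly in the squarefree polynomial $\mathfrak n\in\mathbb F_q[T]$ of degree $n$,*
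$$\operatorname{rank}J_0(\mathfrak n)(\mathbb F_q(T))=\bigl(\tfrac12+o(1)\bigr)\dim J_0(\mathfrak n),$$
*and the same holds for the analytic rank. Moreover $J_0(\mathfrak n)$ has a quotient of dimension $(1-o(1))\dim J_0(\mathfrak n)$ which has finite Tate–Shafarevich group and satisfies the full conjecture of Birch and Swinnerton-Dyer.*

We deduce this from the prediction of Katz and Sarnak, which we prove in the same limit over any curve; see Theorem 1.3.1.

### 0.2. *The method*

The theorems of Katz and Sarnak [Ka-Sa] concern $L$-functions parametrized by the points of a variety, and rest on Deligne's equidistribution theorem. No such parametrization of the newforms of a given level is known. Katz [Kat 2], and then Forey, Fresán and Kowalski [F-F-K], treated families indexed by the characters of a commutative group. From them we take the idea of discarding negligible perverse sheaves and reading moments as multiplicities.

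Convolution on a group is replaced here by a Hecke functor $H$, integrated over the curve. On the eigensheaves of Drinfeld [Dri 2] and Heinloth [Hei], its eigenvalue is the cohomology group that computes the $L$-function. We apply the powers of $H$ to the intersection complex $W$ of a general point of the stack of parabolic bundles. The results are pure, and they are perverse up to negligible summands. An exactness property of this kind is due to Gaitsgory [Gai], and the purity of Hecke kernels was applied to automorphic families by Sawin and Templier [Sa-Te].

It remains to decide when $W$ reappears in $H^rW$. For $r\le8$ this is a count of closed walks. For larger $r$ we cannot use Tannakian duality directly, since we only have an action on a category. However, an eigensheaf shows that the algebra formed by the morphisms $W\to H^rW$ satisfies a polynomial identity. Its simple equivariant quotient is then induced from a reductive subgroup, like an ergodic action of type I (compare [Was]). Larsen's eighth moment criterion, proved by Guralnick and Tiep [Gu-Ti], identifies that subgroup.

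### 0.3. *Plan of the paper*

Chapter 1 defines the family and states the equidistribution theorem. Chapter 2 describes the stack of parabolic bundles, the Hecke functor and the eigensheaves. Chapter 3 contains the central geometric result, Theorem 3.4.1. In Chapter 4 we pass to trace functions, and then to ranks. The appendix proves the form of Larsen's criterion that we need.

### 0.4. *Scope of the results*

We prove nothing for fixed $q$, and nothing over $\mathbb Q$. The lower bounds on the degree of the level come from the proof and are not meant to be sharp. The theorem of [Gu-Ti] depends on the classification of finite simple groups. For sheaves on stacks we use [La-Ol] and the trace formula of [Sun].

## 1. Newforms and Frobenius classes

### 1.1. *The data*

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$, with function field $F$. Put $k=\overline{\mathbb F}_q$. Let $N$ be a reduced effective divisor on $X$ with
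$$\deg N\ge g+15 .$$
Let $\chi$ be an idele class character with $\chi^2=1$, possibly trivial, whose conductor $\mathfrak f$ is disjoint from $N$. It defines a smooth double cover $X'\to X$, possibly disconnected. Choose $\ell\in\{2,3\}$ prime to $q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\mathcal L$ be the anti-invariant part of the direct image of the constant sheaf on $X'$.

Let $\mathcal F$ be the set of cuspidal representations $\pi$ of $\mathrm{PGL}_2(\mathbb A_F)$ of conductor $N$. Such a $\pi$ is unramified outside $N$, and is an unramified twist of the Steinberg representation at each closed point $v\in N$. Write $w_v(\pi)=\pm1$ for its Atkin–Lehner signs, and $w_{N'}(\pi)=\prod_{v\in N'}w_v(\pi)$ for $N'\subset N$. Put
$$D=3g-3+\deg N,\qquad d=4g-4+\deg N+2\deg\mathfrak f .$$

### 1.2. *The $L$-functions*

Let $j:X-N\to X$ be the inclusion. The Langlands correspondence (see [Laf]) attaches to $\pi\in\mathcal F$ a local system $\sigma_\pi$ of rank two on $X-N$. It is pure of weight one, has determinant $\overline{\mathbb Q}_\ell(-1)$, and has nontrivial unipotent monodromy at each point of $N$. Being geometrically semisimple, it is geometrically irreducible. The trace $a_\pi(v)$ of Frobenius on the stalk of $j_*\sigma_\pi$ is the Hecke eigenvalue for $v\notin N$, and equals $-w_v(\pi)$ for $v\in N$.

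Consider the geometrically simple perverse sheaf $\mathcal V_\pi=j_*\sigma_\pi\otimes\mathcal L\,(1)[1]$ on $X$. Its only cohomology group is
$$V_\pi=H^0(X_k,\mathcal V_\pi).$$
This space has dimension $d$, is pure of weight zero [Del], and carries a nondegenerate symmetric cup product $b$. The semisimple part of Frobenius therefore defines a conjugacy class $\Theta_\pi$ in the compact group $\mathrm O(d)$. We have
$$L(s,\pi\otimes\chi)=\det(1-q^{1/2-s}\Theta_\pi),\qquad \det(-\Theta_\pi)=\chi(N)\,w_N(\pi).\tag{1.2.1}$$
The second formula is the usual expression for the root number.

### 1.3. *Statement of the equidistribution theorem*

**THEOREM 1.3.1.** *One has $|\mathcal F|=2q^D+O(q^{D-1/2})$. For every nontrivial irreducible representation $\rho$ of $\mathrm O(d)$,*
$$\sum_{\pi\in\mathcal F}\operatorname{tr}\rho(\Theta_\pi)=O(q^{D-1/2}).$$
*The constants depend only on $g$, $\deg N$, $\deg\mathfrak f$ and $\rho$. In particular, as $q\to\infty$ with $g$, $\deg N$ and $\deg\mathfrak f$ fixed, the classes $\Theta_\pi$ become equidistributed for the Haar measure of $\mathrm O(d)$.*

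All implied constants below have this dependence, and we may assume that $q$ is large. The triples $(X,N,X')$ with given invariants occur in one family of finite type over $\mathbb Z$. So do the stacks of finite type and the morphisms that we construct from them. The Lang–Weil estimates for these objects are therefore uniform.

## 2. Parabolic bundles

### 2.1. *The stack $\mathcal B$*

A *parabolic bundle* is a vector bundle $E$ of rank two on $X$ with a subsheaf $E^-$ such that $E/E^-$ is an invertible $\mathcal O_N$-module. Equivalently, a line is marked in each fibre of $E$ over $N$. Morphisms are required to preserve $E^-$. Let $\mathcal B$ be the stack of parabolic bundles modulo tensoring by line bundles. It is smooth of dimension $D$ and has two geometric components, given by the parity of $\deg E$. Moreover
$$\mathcal B(\mathbb F_q)=\mathrm{PGL}_2(F)\backslash \mathrm{PGL}_2(\mathbb A_F)/K_0(N).$$
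We give a point the mass $1/|\mathrm{Aut}|$.

For $N'\subset N$, the Atkin–Lehner involution $w_{N'}$ replaces $(E^-\subset E)$ by $(E(-N')\subset E^-)$ near $N'$. For $v\in N$, let $\phi_v$ be the map that forgets the line at $v$. A function is *new* if, for every $v\in N$, it sums to zero over each fibre $\mathbb P^1(k(v))$ of $\phi_v$ and of $\phi_v\circ w_v$.

Neither a character nor a unitary principal series contains a nonzero Iwahori-fixed vector with these two vanishing properties. So a square-integrable new function is cuspidal. The space of these functions has an orthonormal basis of real-valued newforms $\varphi_\pi$, $\pi\in\mathcal F$. Let $\Pi$ be the orthogonal projection onto it.

Let $\mathcal U\subset\mathcal B$ be the open substack of finite type where every line subbundle $L\subset E$ satisfies $2\deg L-\deg E<2g+\deg N$. A geometric point outside $\mathcal U$ has the form $\xi\oplus\mathcal O$, with $\deg\xi\ge2g+\deg N$ and each marked line equal to one of the summands. This follows from $H^1(\xi(-N))=0$.

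### 2.2. *The good open substack*

Let $\mathfrak g_E$ be the sheaf of parabolic endomorphisms of $E$ modulo scalars. Call a geometric point $E$ *good* if $H^0(\mathfrak g_E\otimes M)=0$ for all line bundles $M$ of degree $4$. Every morphism $E\to E\otimes M$ with $\deg M\le4$ is then scalar, and $E$ has trivial automorphism group in $\mathcal B$.

The good points form an open substack $\mathcal B^\circ\subset\mathcal U$. It is an algebraic space, and it is stable under the $w_{N'}$.

**LEMMA 2.2.1.** *The substack $\mathcal B^\circ$ is dense in $\mathcal B$.*

*Proof.* Take $E=\mathcal O\oplus L$ with $\deg L\in\{0,1\}$. We show that a general choice of marked lines is good. We have $\mathcal End(E)/\mathcal O=L^{-1}\oplus\mathcal O\oplus L$.

Fix $z$ geometric points of $N$. Consider the pairs $(M,[\theta])$, where $\theta$ is a nonzero section of this bundle twisted by $M$, vanishing at these points and at no other point of $N$. For each $M$ such sections lie in a space of dimension at most $15-z$. The pairs thus form a family of dimension at most $g+14-z$. A nonscalar matrix of size two preserves at most two lines. Hence the markings preserved by some $\theta$ form a set of dimension at most $g+14<\deg N$. $\square$

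### 2.3. *Counting points*

For $E\in\mathcal B^\circ(\mathbb F_q)$ let $\delta_E$ be its characteristic function, which has norm one.

**LEMMA 2.3.1.**

(i) *$|\mathcal B^\circ(\mathbb F_q)|=2q^D+O(q^{D-1/2})$.*

(ii) *There are $O(q^{D-1})$ isomorphism classes in $(\mathcal U-\mathcal B^\circ)(\mathbb F_q)$.*

(iii) *For nonempty $N'\subset N$, the involution $w_{N'}$ fixes $O(q^{D-1})$ points of $\mathcal B^\circ(\mathbb F_q)$.*

(iv) *$\sum_{E\in\mathcal B^\circ(\mathbb F_q)}\|\delta_E-\Pi\delta_E\|^2=O(q^{D-1})$.*

*Proof.* (i) follows from Lemma 2.2.1.

(ii) The number of classes is the mass of the inertia stack of $\mathcal U-\mathcal B^\circ$. We show that this stack has dimension at most $D-1$. Over points with finite automorphism group this is Lemma 2.2.1.

Any other $E$ has a nonscalar endomorphism. So either it is a sum of two parabolic line bundles, or it is an extension of a parabolic line bundle $L_2$ by another one $L_1$, with $\operatorname{Hom}(L_2,L_1)\ne0$. In the second case the line bundle $\mathcal Hom(L_2,L_1)$ has a section, so its $H^1$ has dimension at most $g$. These points of $\mathcal U$ are thus covered by finitely many families of dimension at most $2g\le D-1$. This also bounds the dimension of the inertia stack over them.

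(iii) A fixed point gives a morphism $\theta:E\to E\otimes M$ with $M^2\cong\mathcal O(N')$. It is nilpotent along $N'$, and its determinant has divisor $N'$. It is not scalar, so $\deg N'\ge10$ if $E$ is good. Its trace vanishes on $N'$, hence everywhere.

Thus $E$ is the direct image of a torsion-free sheaf of rank one on one of finitely many integral, locally planar double covers of $X$. They have arithmetic genus $2g-1+\frac12\deg N'$, and this is the dimension of the family of such sheaves [A-I-K]. The lines over $N'$ are determined by $\theta$. The fixed locus therefore has dimension at most $2g-1+\deg N-\frac12\deg N'\le D-1$.

(iv) The sum is at most the codimension of the new functions among the functions supported on $\mathcal B^\circ(\mathbb F_q)$. Since $w_v$ preserves $\mathcal B^\circ$, it suffices to show that $\phi_v(\mathcal B^\circ(\mathbb F_q))$ has $O(q^{D-1})$ classes.

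Let $\bar E=\phi_v(E)$ with $E$ good, and let $e=\deg v$. The good markings of $\bar E$ at $v$ form a nonempty open subset of a form of $(\mathbb P^1)^e$, so $\gg q^e$ of them are rational. Let $x$ be a geometric point over $v$. An infinitesimal automorphism of $\bar E$ preserving the other $e-1$ lines of $E$ over $v$ is a section of $\mathfrak g_E(x)$, hence zero. So $\bar E$ has $O(q^{e-1})$ rational automorphisms. Therefore $\gg q$ good classes lie over $\bar E$, and we conclude by (i). $\square$

### 2.4. *The Hecke functor*

Let $\mathrm{Hk}$ classify, modulo line bundles, a point $x\in X$ and a morphism of parabolic bundles $E\to E'$ whose determinant has divisor $x$. Let $p,p':\mathrm{Hk}\to\mathcal B$ record $E$ and $E'$. They are exchanged by the involution $(E\to E')\mapsto(E'\to E(x))$.

The map $\varpi=(x,p'):\mathrm{Hk}\to X\times\mathcal B$ is a conic bundle, smooth over $X-N$. Near a point of $N$ with coordinate $t$, it has the equation $u_0v_1=t\,u_1v_0$ in $\mathbb P(E')\times\mathbb P(E'^-)$. So $p$ and $p'$ are smooth and proper of relative dimension two.

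Over $x\in N$ the conic consists of the fibres of $\phi_x$ and $\phi_x\circ w_x$ through $w_xE'$, crossing at that point. Consequently, for every $x\in X(\mathbb F_q)$, including those in $N$,
$$\sum_{h\in\varpi^{-1}(x,E')(\mathbb F_q)}\varphi_\pi(p(h))=a_\pi(x)\,\varphi_\pi(E').\tag{2.4.1}$$

Let $\langle2\rangle$ denote the shift $[2]$ combined with the twist that multiplies Frobenius by $-q^{-1}$. For a complex $K$ on $\mathcal B$ put
$$\widetilde HK=\varpi_*(p^*K\otimes x^*\mathcal L)\langle2\rangle,\qquad HK=\mathrm{pr}_{\mathcal B,*}\widetilde HK .$$
The functor $H$ preserves purity and weights. It has two further structures, both defined over $\mathbb F_q$.

*Adjunction.* The stack $\mathrm{Hk}\times_XX'$ is again smooth and proper of relative dimension two over $\mathcal B$, for both projections. The functor it defines is therefore its own right adjoint, and so is its anti-invariant part $H$. Let $\eta:\mathrm{id}\to H^2$ and $\varepsilon:H^2\to\mathrm{id}$ be the unit and counit. The counit restricts to the chains $E\to E'\to E(x)$, multiplies $\mathcal L\otimes\mathcal L\to\overline{\mathbb Q}_\ell$, and integrates over the conic and then over $X$.

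*Commutativity.* Let $m$ send a chain $E\to E'\to E''$, with modifications at $x_1,x_2$, to $(x_1,x_2,E\to E'')$. This map is proper, has smooth source, and is birational onto its image. Its fibres have dimension at most one. A fibre is infinite only if $x_1=x_2=x$ and either $E=E''(-x)$ or $E^-=E''^-(-x)$. For fixed $E''$ this is a locus of dimension one in a fourfold, so $m$ is small. Hence $m_*\overline{\mathbb Q}_\ell$ is a shifted intersection complex, and the exchange of $x_1$ and $x_2$ lifts to it canonically. This gives an involution $c$ of $H^2$.

### 2.5. *Eigensheaves*

Write $f_K$ for the trace function of $K$.

**THEOREM 2.5.1** (Drinfeld, Heinloth). *For each $\pi\in\mathcal F$ there is a pure perverse sheaf $A_\pi$ on $\mathcal B$, geometrically simple on each component, such that:*

(i) *$f_{A_\pi}$ is a nonzero multiple of $\varphi_\pi$;*

(ii) *$\widetilde HA_\pi\cong\mathcal V_\pi\boxtimes A_\pi$ over $\mathbb F_q$;*

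(iii) *over pairs of distinct points outside $N$, the twice iterated isomorphism respects the exchange of the points, up to a sign independent of $\pi$ and of the component.*

*Proof.* We may take $\chi=1$, by the projection formula. Theorem 2.5 of [Hei], which extends [Dri 2], starts from an irreducible local system $\sigma$ of rank two with nontrivial unipotent monodromy along $N$. It produces a Hecke eigensheaf $A$ on the stack of parabolic bundles, perverse and irreducible on each component.

Over $X-N$ the eigenproperty has the meaning of [F-G-V]. Up to fixed shifts and twists, the elementary Hecke functor takes $A$ to $\sigma\boxtimes A$, its iterate is $S_2$-equivariant, and tensoring by $\mathcal O(x)$ takes $A$ to $\det\sigma\boxtimes A$. The sheaf $A$ is obtained by descent from the Fourier transform of Laumon's sheaf, and is pure if $\sigma$ is. We take for $\sigma$ the constant twist of $\sigma_\pi$ that gives (ii) over $X-N$. Three points need comment.

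First, the central eigenvalue is trivial. So $A$ is invariant under the Picard stack and descends to $\mathcal B$, by [B-B-D, 4.2.5–4.2.6].

Second, [Hei] takes the points of $N$ to be rational. The construction does not use an ordering of these points, so $A$ and its eigenproperty descend to $\mathbb F_q$ in general. By the $S_2$-equivariance, $f_A$ has the Hecke eigenvalues of $\pi$ at all closed points outside $N$. It is thus a multiple of $\varphi_\pi$, by strong multiplicity one. On reduced divisors prime to $N$, Laumon's sheaf is the symmetric power of $\sigma$. So the Fourier coefficients of $f_A$ at such divisors of large degree are nonzero constants times $\prod_v a_\pi(v)$. These do not all vanish, which gives (i).

Third, we extend (ii) across $N$. By the decomposition theorem, $\widetilde HA$ differs from $\mathcal V_\pi\boxtimes A$ by a pure complex supported over $N$. Over each finite extension of $\mathbb F_q$, the trace function of $A$ is a newform. By (2.4.1), the trace functions of this difference all vanish. Being pure, it is zero. $\square$

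**LEMMA 2.5.2.** *The stalks of $A_\pi$ vanish outside $\mathcal U$.*

*Proof.* Work over $k$. At each point of $N$, fix which summand of $\xi\oplus\mathcal O$ is marked. Let $A_m$ be the pullback of $A_\pi$ to $\operatorname{Pic}^m$ under $\xi\mapsto\xi\oplus\mathcal O$. Let $m\ge2g+\deg N$ and $x\notin N$.

One modification of $\xi\oplus\mathcal O$ at $x$ is equivalent to $\xi(x)\oplus\mathcal O$. The others form an affine line. It contains $\xi(-x)\oplus\mathcal O$, and the automorphisms coming from $H^0(\xi(-N))$ act transitively on it. With $a_\pm(x,\xi)=\xi(\pm x)$, we obtain a distinguished triangle on $(X-N)\times\operatorname{Pic}^m$:
$$a_-^*A_{m-1}[-2]\to\sigma_\pi[-1]\boxtimes A_m\to a_+^*A_{m+1}\to .$$

Suppose that $A_m$ has a simple perverse constituent $S$. The maps $a_\pm$ are smooth with connected fibres. So the simple sheaf $\sigma_\pi[1]\boxtimes S$ is isomorphic to $a_\pm^*S'[1]$, for some simple $S'$. Restricting to $\{x\}\times\operatorname{Pic}^m$ shows that $S\oplus S$ is a translate of $S'$, which is impossible. $\square$

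## 3. A geometric statement

### 3.1. *Fibre functors*

For a complex $K$ on $\mathcal B_k$ put
$$\Phi_\pi(K)=R\Gamma_c(\mathcal B_k,K\otimes A_\pi).$$
By Lemma 2.5.2 this depends only on $K|_{\mathcal U}$. Its cohomology groups $\Phi^i_\pi(K)$ are finite-dimensional and vanish for large $i$. For a complex on $X_k\times\mathcal B_k$, the same formula relative to $X_k$ defines a complex on $X_k$.

The projection formula and the symmetry of $\mathrm{Hk}$ move the Hecke functor from $K$ to $A_\pi$. This gives natural isomorphisms, compatible with Frobenius,
$$\Phi_\pi(\widetilde HK)\cong\mathcal V_\pi\otimes\Phi_\pi(K),\qquad\Phi^i_\pi(HK)\cong V_\pi\otimes\Phi^i_\pi(K).\tag{3.1.1}$$
Let $b^\vee\in V_\pi\otimes V_\pi$ be the tensor dual to $b$.

**LEMMA 3.1.2.** *Replace $c$ by $-c$ if necessary, once and for all. Let $K$ be supported on one component of $\mathcal B$, with $\Phi^i_\pi(K)\ne0$. Under (3.1.1), $c_K$ induces the flip of $V_\pi\otimes V_\pi$. The morphisms $\varepsilon_K$ and $\eta_K$ induce nonzero multiples of $b\otimes1$ and $b^\vee\otimes1$.*

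*Proof.* Both $c$ and $\varepsilon$ come from morphisms of kernels, so their effect can be computed on $A_\pi$.

For $c$ we obtain an equivariant structure on $\mathcal V_\pi\boxtimes\mathcal V_\pi\boxtimes A_\pi$, which is simple on each component. The structure is determined on a dense open subset of $X^2$, where Theorem 2.5.1(iii) describes it.

For $\varepsilon$, restriction to the diagonal and integration over the conics give a morphism
$$(\mathcal V_\pi\otimes\mathcal V_\pi)\boxtimes A_\pi\to\overline{\mathbb Q}_\ell[2]\boxtimes A_\pi .$$
On each component $A_\pi$ is simple. By the Künneth formula, the morphism comes from a pairing $\mathcal V_\pi\otimes\mathcal V_\pi\to\overline{\mathbb Q}_\ell[2]$. Such a pairing is unique up to a scalar, since $\sigma_\pi$ is irreducible. Integrating over $X$ gives a multiple of $b$.

Now apply $\Phi^i_\pi$ to the identities $H\varepsilon_K\circ\eta_{HK}=1$ and $\varepsilon_{HK}\circ H\eta_K=1$. The first shows that the multiple is nonzero. The second determines the map induced by $\eta_K$. $\square$

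### 3.2. *Purity and negligible summands*

Fix $E\in\mathcal B^\circ(\mathbb F_q)$. Let $W$ be the intermediate extension to $\mathcal B$ of the skyscraper sheaf at $E$, and put
$$K_r=H^rW .$$
These complexes are pure of weight zero. Apply the decomposition and relative hard Lefschetz theorems successively to $\varpi$ and $\mathrm{pr}_{\mathcal B}$. Over $k$, they show that $K_r$ is a locally finite direct sum of shifted simple perverse sheaves.

Call a complex *negligible* if $\Phi_\pi$ kills it for every $\pi\in\mathcal F$.

**PROPOSITION 3.2.1.** *For $i\ne0$ the perverse sheaf ${}^p\mathcal H^i(K_r)$ is negligible.*

*Proof.* By (3.1.1), $H$ preserves negligible complexes. By induction it suffices to take a simple summand $S$ of ${}^p\mathcal H^0(K_r)$ which is not negligible, and to prove that $HS$ is perverse up to negligible summands.

Let $T[a]$ be a summand of $\widetilde HS$, with $T$ simple. By (3.1.1), each perverse cohomology sheaf of $\Phi_\pi(T)$ is a sum of copies of $\mathcal V_\pi$. Hence $T$ is negligible if it is supported over one point of $X$, or if it has the form $\overline{\mathbb Q}_\ell[1]\boxtimes S'$.

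Suppose that $a=0$. If $\mathrm{pr}_{\mathcal B,*}T$ is not perverse, then $T$ has the form $\overline{\mathbb Q}_\ell[1]\boxtimes S'$, by [B-B-D, 4.2.6]. So it is negligible.

Suppose that $a\ne0$. By the hard Lefschetz theorem we may assume that $a=1$. Let $X^\circ$ be the complement of $N$ and $\mathfrak f$. It suffices to show that $T$ vanishes over $X^\circ$. Otherwise, adjunction gives over $X^\circ$ a nonzero morphism
$$\varpi^*T[1]\to p^*S\otimes x^*\mathcal L[2]$$
between simple perverse sheaves. It is an isomorphism.

Restrict it to the fibre over some $x\in X^\circ(k)$. There $p$ and $p'$ are $\mathbb P^1$-bundles, and we obtain $p'^*S'\cong p^*S$ for a complex $S'$ on $\mathcal B_k$. The functor $h=p'_*p^*[1]\cong p_*p'^*[1]$ at $x$ then satisfies
$$hS\cong S'[1]\oplus S'[-1],\qquad hS'\cong S[1]\oplus S[-1].$$
On the other hand $\Phi_\pi(hK)\cong\Phi_\pi(K)^{\oplus2}$ for all $K$. Hence $\Phi_\pi(S)[-2]$ is a summand of $\Phi_\pi(S)^{\oplus4}$. Since $\Phi_\pi(S)$ is bounded above, it vanishes for all $\pi$. This contradicts the choice of $S$. $\square$

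### 3.3. *Closed walks*

**PROPOSITION 3.3.1.** *For even $r\le8$, the stalk $\mathcal H^0(K_r)_E$ has dimension at most $(r-1)!!$.*

*Proof.* Consider the projective variety of chains $E_0\to E_1\to\dots\to E_r=E$, with modifications at $x_1,\dots,x_r$. Let $C_r$ be the closed subvariety where $E_0$ lies in the closure of the point $E$.

For such a chain, semicontinuity and the properness of the Picard scheme give a nonzero morphism $E\to E_0\otimes M$, with $\deg M=r/2$. Its composite with $E_0\otimes M\to E\otimes M$ is nonzero, and it is scalar because $E$ is good. So the first morphism is injective. By degrees it is an isomorphism. Thus $E_0=E(-Z)$, where $2Z=x_1+\dots+x_r$.

In particular $C_r$ maps to the single point $E$. By proper base change,
$$\mathcal H^0(K_r)_E=H^{2r}\bigl(C_r,\ x_1^*\mathcal L\otimes\dots\otimes x_r^*\mathcal L\bigr).$$
It suffices to show that $\dim C_r\le r$, with at most $(r-1)!!$ components of dimension $r$.

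Stratify $C_r$ by the coincidences among the $x_i$ and by their incidences with $N$. Each point $x$ that occurs does so an even number $2a$ of times, and modifications at distinct points are independent.

If $x\in N$, each step moves in a conic and the last step is forced. This point contributes at most $2a-1$ to the dimension.

If $x\notin N$, the steps form a closed walk of length $2a$ in the tree of lattices at $x$. Exactly $a$ steps move towards the starting vertex, and these are forced. Together with the position of $x$, the contribution is at most $a+1$. This equals $2a$ only when $a=1$.

So a stratum of dimension $r$ corresponds to a partition of $\{1,\dots,r\}$ into pairs. It is a $(\mathbb P^1)^{r/2}$-bundle over an open subset of $X^{r/2}$, hence irreducible. There are $(r-1)!!$ such partitions. $\square$

### 3.4. *The geometric theorem*

Let $\rho$ be an irreducible representation of $\mathrm O(d)$ which is nontrivial on $\mathrm{SO}(d)$. Choose $r$ and an equivariant projector $e_\rho$ of $(\mathbb C^d)^{\otimes r}$ with image isomorphic to $\rho$.

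**THEOREM 3.4.1.** *There is a direct summand $P$ of ${}^p\mathcal H^0(K_r)|_{\mathcal U}$, defined over $\mathbb F_q$, such that:*

(i) *$\Phi^i_\pi(P)\cong\rho(V_\pi)\otimes\Phi^i_\pi(W)$, compatibly with Frobenius, for all $\pi$ and $i$;*

(ii) *the stalk of $P$ at $E$ is concentrated in degrees $\le-1$.*

*Proof.* If $W$ is negligible, take $P=0$. Assume that it is not. By Lemma 3.1.2, the scalar $\kappa=\varepsilon_W\circ\eta_W$ is nonzero. For all $\pi$ and $i$, the endomorphism $\kappa^{-1}\eta_W\circ\varepsilon_W$ of $K_2$ induces the orthogonal projection of $V_\pi\otimes V_\pi$ onto $\mathbb Cb^\vee$.

By Brauer's theorem, $e_\rho$ is a noncommutative polynomial in the adjacent transpositions and this projection, placed in the last two factors. Substitute the corresponding endomorphisms of $K_r$. We obtain $e\in\operatorname{End}(K_r)$, defined over $\mathbb F_q$, with
$$\Phi^i_\pi(e)=e_\rho\otimes1\quad\text{for all }\pi,i .$$

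The perverse sheaf ${}^p\mathcal H^0(K_r)|_{\mathcal U}$ has finite length. Let $P$ be the generalized eigenspace of $e$ on it for the eigenvalue $1$. By Proposition 3.2.1, the truncation morphisms identify $\Phi_\pi(K_r)$ with $\Phi_\pi({}^p\mathcal H^0K_r)$, compatibly with $e$ and Frobenius. This proves (i).

For (ii) we work over $k$. Choose $\pi$ and $i$ such that $U=\Phi^i_\pi(W)\neq0$, and write $V=V_\pi$. For $s\ge0$ let
$$I_s\subset V^{\otimes s}\otimes\operatorname{End}(U)$$
be the image of $\operatorname{Hom}(W,K_s)$ under $\Phi^i_\pi$. We check the hypotheses of Proposition A.1.1.

We have $I_0=\mathbb C$ because $W$ is simple. Lemma 3.1.2 shows that $b^\vee\otimes1\in I_2$, and that the $I_s$ are stable under permutations and contractions. For $\alpha:W\to K_s$ and $\beta:W\to K_t$, the morphism $H^t\alpha\circ\beta$ gives their product, up to a permutation.

Adjunction provides a bijection $\alpha\mapsto\alpha^\dagger$ from $\operatorname{Hom}(W,K_s)$ to $\operatorname{Hom}(K_s,W)$. Here $\alpha^\dagger$ is $H^s\alpha$ followed by $s$ counits. By Lemma 3.1.2, the scalar $\alpha^\dagger\circ\beta$ equals the pairing $(\alpha,\beta)$ of the appendix, up to a nonzero constant and a reversal of the tensor factors of $\alpha$.

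This scalar can be read on the stalk at $E$. So the rank of the pairing on $I_s$ is at most $\dim\mathcal H^0(K_s)_E$. By Proposition 3.3.1, it is at most $1$ for $s=2$ and at most $105$ for $s=8$. Proposition A.1.1 therefore applies, and gives
$$\gamma\circ e\circ\beta=0\quad\text{for all }\beta:W\to K_r\text{ and }\gamma:K_r\to W .$$

Now ${}^p\mathcal H^0(K_r)$ is a semisimple direct summand of $K_r$. Hence $e$ acts by zero on its $W$-isotypic part, and $P$ has no constituent isomorphic to $W|_{\mathcal U}$. Near $E$ the stack is an algebraic space. Any other simple perverse sheaf thus has stalk at $E$ in degrees $\le-1$. $\square$

## 4. From sheaves to ranks

### 4.1. *Uniform estimates*

From now on trace functions are restricted to $\mathcal U(\mathbb F_q)$, which contains the support of every $\varphi_\pi$.

**LEMMA 4.1.1.** *Uniformly in $E$, one has*
$$\|f_W-\delta_E\|=O(q^{-1/2}),\qquad\|f_P\|=O(1),\qquad f_P(E)=O(q^{-1/2}).$$

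*Proof.* We use the following results of Sawin [Saw, §6]. Complexes on quasi-projective varieties have a complexity, which bounds their Betti numbers and the dimensions of their stalks. For varieties and morphisms in a fixed family of finite type over $\mathbb Z$, bounded complexity is preserved by the six operations and by passage to simple perverse constituents. The number of these constituents is also bounded.

The complex $K_r|_{\mathcal U}$ depends only on the restriction of $W$ to an open substack of finite type determined by $r$. Such a substack is the quotient of a quasi-projective variety by a general linear group, and torsors under this group are Zariski locally trivial. So the pullbacks of $W$, $K_r$ and $P$ to these varieties are obtained from constant sheaves by boundedly many of the operations above. They have bounded complexity, uniformly in $E$ and in $(X,N,X')$.

The third estimate now follows from Theorem 3.4.1(ii), since $P$ has weight zero.

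For the second, write $\mathcal U=[\widetilde{\mathcal U}/\mathrm{GL}_m]$. The Verdier dual $P^\vee$ has trace function $\overline{f_P}$ [Kat 1, 1.8.1]. Hence $|\mathrm{GL}_m(\mathbb F_q)|\,\|f_P\|^2$ is the alternating trace of Frobenius on $H^*_c(\widetilde{\mathcal U}_k,P\otimes P^\vee)$. By perversity these groups vanish in degrees $>2m^2$. Their weights are at most their degrees, and their dimensions are bounded. The trace is thus $O(q^{m^2})$.

For the first estimate, apply the same argument to the restriction of the self-dual sheaf $W$ to $\mathcal U-\mathcal B^\circ$. This restriction lies in perverse degrees $\le-1$, so we gain a factor $q^{-1}$ in the square of the norm. $\square$

### 4.2. *Proof of the equidistribution theorem*

We compute the trace of an operator on the space of newforms in the orthonormal basis of point masses on $\mathcal U(\mathbb F_q)$. If the operator has bounded norm, the points outside $\mathcal B^\circ$ contribute $O(q^{D-1})$, by Lemma 2.3.1(ii). By parts (i) and (iv) of that lemma and the Cauchy–Schwarz inequality,
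$$\sum_{E\in\mathcal B^\circ(\mathbb F_q)}\|\delta_E-\Pi\delta_E\|=O(q^{D-1/2}).\tag{4.2.1}$$

Taking the trace of $\Pi$ gives the formula for $|\mathcal F|$. Taking the trace of $w_{N'}\Pi$, and using Lemma 2.3.1(iii), gives
$$\sum_{\pi\in\mathcal F}w_{N'}(\pi)=O(q^{D-1/2})\qquad(\emptyset\ne N'\subset N).\tag{4.2.2}$$
By (1.2.1), this settles the case $\rho=\det$.

Any other nontrivial irreducible $\rho$ is nontrivial on $\mathrm{SO}(d)$. Let $T_\rho$ be the operator that multiplies $\varphi_\pi$ by $\operatorname{tr}\rho(\Theta_\pi)$ and kills $\ker\Pi$. Its norm is at most $\dim\rho$. Fix $E\in\mathcal B^\circ(\mathbb F_q)$. Theorems 2.5.1(i) and 3.4.1(i), with the trace formula on $\mathcal U$, give
$$\Pi f_P=T_\rho f_W .$$
By Lemma 4.1.1,
$$\langle T_\rho\delta_E,\delta_E\rangle=\langle f_P,\Pi\delta_E\rangle+O(q^{-1/2})
=f_P(E)+O\bigl(\|\delta_E-\Pi\delta_E\|+q^{-1/2}\bigr),$$
and $f_P(E)=O(q^{-1/2})$. Summing over $E$ and using (4.2.1), we find $\operatorname{tr}T_\rho=O(q^{D-1/2})$. Equidistribution follows by the Peter–Weyl theorem. This proves Theorem 1.3.1. $\square$

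**COROLLARY 4.2.3.** *The proportion of $\pi\in\mathcal F$ for which $L(s,\pi\otimes\chi)$ vanishes to order at least two at $s=\frac12$ tends to zero as $q\to\infty$. This is uniform for bounded $g$, $\deg N$ and $\deg\mathfrak f$.*

*Proof.* The elements of $\mathrm O(d)$ having $1$ as a multiple eigenvalue form a closed set of measure zero. $\square$

### 4.3. *End of the proof of the rank theorem*

Take $X=\mathbb P^1$, a monic squarefree $\mathfrak n$ of degree $n\ge14$, and $N=\operatorname{div}_0(\mathfrak n)+\infty$. Then $\deg N\ge15$ and $D=n-2$. Let $\mathcal F^+\subset\mathcal F$ be defined by $w_\infty(\pi)=-1$, which means that $\pi_\infty$ is the Steinberg representation. We recall three known results.

(a) The variety $J_0(\mathfrak n)$ is isogenous to $J^{\rm old}\times\prod J_\pi$, where $\pi$ runs over the Galois orbits in $\mathcal F^+$ ([Dri 1], [Ge-Re]). The dimension of $J_\pi$ is the size of the orbit, and a number field of that degree acts on $J_\pi$ up to isogeny. Its $L$-function is the product of the $L(s-\frac12,\pi')$ over the orbit; these factors all vanish to the same order at $s=1$. By the genus formula [Gek], the dimension of $J^{\rm old}$ and the degree of its $L$-function are $O(q^{n-3})$.

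(b) The rank of an abelian variety over a global function field is at most its analytic rank [Tat]. If equality holds, its Tate–Shafarevich group is finite and the full Birch and Swinnerton-Dyer formula holds [Ka-Tr].

(c) Let $F'/F$ be a separable quadratic extension, inert at $\infty$ and split at the primes dividing $\mathfrak n$, with character $\chi$. If $L(s,\pi)L(s,\pi\otimes\chi)$ has a simple zero at $s=\frac12$, then $J_\pi(F')$ is infinite. This follows from the Gross–Zagier formula [Qiu, Theorem 1.2.1], for the incoherent quaternion algebra ramified only at $\infty$. That formula holds in every characteristic and extends the one of Rück and Tipp [Rü-Ti].

*Proof of Theorem 0.1.1.* Apply (4.2.2) with $N'=\infty$, $N$ and $N-\infty$. We find that $|\mathcal F^+|\sim q^{n-2}\sim\dim J_0(\mathfrak n)$, and that each root number occurs for a proportion $\frac12+o(1)$ of $\mathcal F^+$.

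We choose $F'$ as in (c). For odd $q$, take $F'=F(\sqrt{1+u\mathfrak n^2})$ with $u\in\mathbb F_q$ a nonsquare. For even $q$, adjoin a root of $y^2+y=u\mathfrak n/(\mathfrak n+1)$, with $u\in\mathbb F_q$ of absolute trace $1$. In both cases $\deg\mathfrak f\le2n$ and $\chi(N)=-1$. So $\pi$ and $\pi\otimes\chi$ have opposite root numbers.

Let $\mathcal G\subset\mathcal F^+$ be the set of $\pi$ for which both $L(s,\pi)$ and $L(s,\pi\otimes\chi)$ vanish to order at most one at $s=\frac12$. It is a union of Galois orbits. By Corollary 4.2.3, applied to the trivial character and to $\chi$, it has density $1-o(1)$.

Let $\pi\in\mathcal G$. If its root number is $+1$, then $J_\pi$ has analytic rank zero, and rank zero by (b).

If its root number is $-1$, then $L(s,\pi)$ has a simple zero and $L(\frac12,\pi\otimes\chi)\ne0$. By (c), $J_\pi(F')$ is infinite. By (b), the twist of $J_\pi$ by $\chi$ has rank zero over $F$. Hence $J_\pi(F)\otimes\mathbb Q$ is a nonzero vector space over a field of degree $\dim J_\pi$. By (b) again, the rank and the analytic rank of $J_\pi$ both equal $\dim J_\pi$.

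The product of the $J_\pi$ over the orbits in $\mathcal G$ is the required quotient, up to isogeny. Its rank is $(\frac12+o(1))\dim J_0(\mathfrak n)$. Each $L(s,\pi)$ has degree $n-3$, so the remaining factors have total analytic rank $o(q^{n-2})$. By (b) the same bound holds for their rank. $\square$

## A. Appendix

### A.1. *Larsen's criterion with matrix coefficients*

Let $(V,b)$ be a nondegenerate complex quadratic space of dimension at least $5$, and put $G=\mathrm O(V)$. Let $U\ne0$ be a finite-dimensional vector space. Suppose given subspaces $I_r\subset V^{\otimes r}\otimes\operatorname{End}(U)$, for $r\geq 0$, such that:

- $I_0=\mathbb C\cdot1$ and $b^\vee\otimes1\in I_2$;
- $I_rI_s\subset I_{r+s}$, for the product that concatenates tensors and composes endomorphisms;
- $I_r$ is stable under $S_r$, and contraction with $b$ maps $I_{r+2}$ into $I_r$.

For an orthonormal basis $(\lambda_i)$ of $V^{\otimes r}$ and $\alpha,\beta\in I_r$, put
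$$(\alpha,\beta)=\sum_ib(\lambda_i,\alpha)\,b(\lambda_i,\beta)\in I_0=\mathbb C .$$

**PROPOSITION A.1.1.** *Assume that this pairing has rank at most $1$ on $I_2$ and at most $105$ on $I_8$. Let $\rho\subset V^{\otimes r}$ be an irreducible subrepresentation of $G$ on which $\mathrm{SO}(V)$ acts nontrivially. Then $(\alpha,\beta)=0$ for all $\alpha\in I_r$ and all $\beta\in I_r\cap(\rho\otimes\operatorname{End}U)$.*

We use two results on polynomial identities, for which see [Row].

- *Kaplansky's theorem.* A simple unital algebra satisfying a polynomial identity is finite-dimensional over its centre.
- *The Artin–Procesi theorem.* Suppose that an algebra satisfies the identities of $m\times m$ matrices, and that no nonzero quotient satisfies those of $(m-1)\times(m-1)$ matrices. Then it is an Azumaya algebra of rank $m^2$ over its centre.

We also use [Gu-Ti, Theorem 1.4]: if $\dim V\ge5$, a reductive subgroup $\Gamma\subset\mathrm O(V)$ with $\dim(V^{\otimes8})^\Gamma\le105$ contains $\mathrm{SO}(V)$. Here $105=\dim(V^{\otimes8})^G$, and $\Gamma$ need not be connected.

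*Proof.* We proceed in four steps.

*The algebra.* For $\alpha\in I_r$ and $\lambda\in V^{\otimes r}$, consider the function $g\mapsto b(g\lambda,\alpha)$ from $G$ to $\operatorname{End}(U)$. These functions span a subalgebra $R\subset\mathcal O(G)\otimes\operatorname{End}(U)$, stable under right translation. Each $\alpha$ defines an equivariant map $V^{\otimes r}\to R$.

Every equivariant map $V^{\otimes r}\to R$ arises in this way. Indeed, by semisimplicity it is a sum of composites $V^{\otimes r}\to V^{\otimes s}\to R$, with the second map coming from $I_s$. By the first fundamental theorem of invariant theory, the first map is built from permutations, $b$ and $b^\vee$. Our hypotheses then apply. In particular $R^G=\mathbb C$.

Let $\bar R$ be the quotient of $R$ by a maximal proper $G$-stable two-sided ideal. Then $\bar R^G=\mathbb C$, and $I_r\to\operatorname{Hom}_G(V^{\otimes r},\bar R)$ is surjective. In terms of these maps $(\alpha,\beta)=\sum_i\alpha(\lambda_i)\beta(\lambda_i)$.

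It suffices to prove that $\mathrm{SO}(V)$ acts trivially on $\bar R$. For then any $\beta$ as in the statement induces the zero map to $\bar R$.

*The Azumaya property.* The algebra $\bar R$ has countable dimension and satisfies a polynomial identity. By Kaplansky's theorem, a simple quotient is finite-dimensional over its centre. This centre is a field of countable dimension over $\mathbb C$, hence equals $\mathbb C$. So there is a surjection $u:\bar R\to M_m(\mathbb C)$.

The map $y\mapsto(g\mapsto u(gy))$ has a proper $G$-stable kernel. It therefore embeds $\bar R$ in $\mathcal O(G)\otimes M_m(\mathbb C)$. The ideal generated by the values of the identities of $M_{m-1}$ is nonzero and $G$-stable, so it is the unit ideal. Thus $\bar R$ is an Azumaya algebra over its centre $Z$. It follows that $Z$ is a $G$-stable subalgebra of $\mathcal O(G)$ without nonzero proper $G$-stable ideals.

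Let $\tau:\bar R\to\mathbb C$ be the invariant linear form with $\tau(1)=1$. It is unique, so it factors through the reduced trace, and $\tau(yy')=\tau(y'y)$. The radical of this bilinear form is a proper $G$-stable two-sided ideal, hence zero. By semisimplicity, the pairing on $\operatorname{Hom}_G(V^{\otimes r},\bar R)$ is then nondegenerate. Our assumptions give
$$\dim\operatorname{Hom}_G(V^{\otimes2},\bar R)\le1,\qquad\dim\operatorname{Hom}_G(V^{\otimes8},\bar R)\le105.\tag{A.1.2}$$

*The centre.* Let $\Gamma\subset G$ be the subgroup that fixes $Z$ pointwise under left translation. Choose a finitely generated $G$-stable subalgebra $Z_0\subset Z$ with the same fixer. Then $\Gamma\backslash G$ is a dense open orbit in $\operatorname{Spec}Z_0$. The ideal $J$ of its complement is nonzero and $G$-stable, so $JZ=Z$.

Choose a finitely generated $G$-stable $Z_1$ between $Z_0$ and $Z$ with $JZ_1=Z_1$. Then $\operatorname{Spec}Z_1$ maps to $\Gamma\backslash G$, and also contains it as a dense open orbit. An orbit of smaller dimension cannot map onto $\Gamma\backslash G$, so $\operatorname{Spec}Z_1=\Gamma\backslash G$. Hence $Z=\mathcal O(\Gamma\backslash G)$, and $\Gamma$ is reductive by Matsushima's criterion.

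*Conclusion.* By Frobenius reciprocity and (A.1.2), $\dim(V^{\otimes8})^\Gamma\le105$. So $\Gamma\supset\mathrm{SO}(V)$. Thus $Z$ is $\mathbb C$ or $\mathbb C\times\mathbb C$, and $\bar R$ is a product of matrix algebras.

Every derivation of $\bar R$ is inner, given by a unique element of reduced trace zero. Differentiating the action therefore gives a $G$-equivariant map
$$\Lambda^2V=\mathfrak{so}(V)\to\bar R .$$
By (A.1.2), the space $\operatorname{Hom}_G(V^{\otimes2},\bar R)$ is spanned by the symmetric form $b$. So this map is zero, and $\mathrm{SO}(V)$ acts trivially on $\bar R$. $\square$
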